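\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\CP{\mathbb{CP}}
\newcommand\Ham{\mathrm{Ham}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\HH{\mathrm{HH}}
\newcommand\gr{\mathrm{gr}}
\newcommand\ev{\mathrm{ev}}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\sA{\mathsf A}
\newcommand\sG{\mathsf G}
\newcommand\sH{\mathsf H}
\newcommand\sK{\mathsf K}
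\newcommand\sS{\mathsf S}

\begin{document}

\title{Uniform torsion bounds for Hamiltonian fibrations\\ via prequantization of loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the failure of a Hamiltonian fibration to split in integral cohomology,
independently of the fiber. Over a finite simply connected base, an explicit multiple of every
class of degree $q$ on the fiber extends to the total space, and the multiple depends only on $q$
and on the torsion in the second homology of the base.
It follows that a closed symplectic $2n$-manifold is equivariantly formal for the universal cover
of its Hamiltonian group in every characteristic $p>2n$.
We also obtain an integral form of the Blanchard--Deligne theorem over simply connected bases,
with denominators that do not depend on the polarization.
\end{abstract}

\section{Introduction}

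A cohomology class on one fiber of a Hamiltonian fibration can be transported to other fibers
by counting holomorphic sections. For this one needs a closed, connected symplectic manifold
$(M,\omega)$ of dimension $2n$, a bundle $P\to B$ with fiber $M$ and structure group
$\Ham(M,\omega)$, and chains of 2-spheres in $B$ that lead from a base point to a variable end point.

Such a chain amounts to a nodal disc with constant boundary. The chains that can be deformed to
the constant one therefore form a component $\cW$ of a pullback,
\begin{equation}\label{diagram}
\xymatrix{
\cW \ar[r]\ar[d] & \cE\ar[d]^{\partial}\\
B\times BS^1\ar[r] & Y\,.
}
\end{equation}
Here $\cE$ is a space of nodal discs in $B$, and $Y$ is the space of unparametrized loops,
a homotopical version of the nonlinear Grassmannian of oriented circles.
Every integral class on $M$ extends over every compact family in $\cW$.
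To extend it over $B$, one has to descend along $\cW\to B$.

Our setting for the descent resembles that of Janssens and Vizman \cite{JV}.
They prove an integrality theorem for the Poisson Lie algebra by passing to the prequantum bundle,
and then to a nonlinear Grassmannian of that bundle, where the group action is Hamiltonian
and can be prequantized in turn.
Here we pass to a prequantum torus bundle $\widehat B\to B$,
and then to its loop space. There the rotation of loops lifts to a torus bundle, and
the weights of the lift at the fixed points fill out the lattice $H_2(B,\Z)$.
Up to a bounded factor, the obstructions to descent turn out to be polynomials of bounded degree
that vanish on this lattice.

The bundle $P$ is said to \emph{split} over a field if all cohomology classes of $M$ extend to $P$.
Over $\mathbb Q$, this holds for hard Lefschetz fibers \cite{Bl,De} (see also \cite{Ha}),
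for compact structure groups \cite{Ki}, and for $B=S^2$ \cite{LMP,Mc}.
Lalonde and McDuff \cite{LM} treated further bases, and asked whether it always holds.
In positive characteristic, splitting was proved for $B=S^2$ by Abouzaid, McLean and Smith \cite{AMS}.
Bai, Pomerleano and Xu extended this to products of Grassmannians, to stably rational varieties,
and to monotone bases with a suitable Gromov--Witten invariant prime to the characteristic \cite{BP,BPX}.

Over a general base, integral splitting fails, and the problem is to bound the failure:
\emph{which multiple of an integral class on $M$ is sure to extend?}
For a compact structure group, the primes that matter are those of
Grothendieck's torsion index \cite{Gro,BP}. For a K\"ahler fiber, Blanchard's argument gives
information in terms of the Lefschetz operators, which depends on $M$ and its polarization.
We know of no earlier bound over a general simply connected base that is independent of the fiber,
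even for smooth projective families.

We give such a bound. Let $B$ be a finite simply connected complex, and let $e$ be the exponent
of the torsion subgroup of $H_2(B,\Z)$. Theorem \ref{main} states that for every abelian group $A$,
\begin{equation}\label{bound}
e^{q}\,\big((2q)!\big)^{q(q+2)}\cdot H^q(M,A)\ \subseteq\ \mathrm{Im}\big(H^q(P,A)\to H^q(M,A)\big)\,.
\end{equation}
If $B$ is $c$-connected with $c\ge2$, the factor can be replaced by $(\lfloor q/(c-1)\rfloor!)^q$.
In particular, $P$ splits in every characteristic $p>4n$ that does not divide $e$.
The case $A=\mathbb Q$ is rational splitting. The content of \eqref{bound} is the control of
torsion, on which a rational statement gives no information.

Flag manifolds show that for 3-connected bases and $p=2,3,5$, the range of degrees in which no
factor $p$ is needed cannot be enlarged by more than two.
Projective bundles show that $e$ cannot be left out of \eqref{bound}.
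We do not claim that the constants are optimal, and we do not know whether the dependence on $e$
can be traded for a dependence on $\dim M$.

\section{Prequantization of the loop space}

In this section and the next, $B$ is a finite, $c$-connected polyhedron with base point $b_0$,
where $c\geq1$ and $\pi_2(B)\simeq\Z^m$ is torsion free.

Complexes are objects of the derived $\infty$-category of abelian groups \cite{Lu}, with
cohomological grading. Tensor products are derived, quotients are cofibers, and algebras are
$E_\infty$-algebras. We write $C\geq j$ if $H^i(C\otimes A)=0$ for all $i<j$ and all abelian groups $A$.
This property is preserved by extensions, and $C\ge j$, $C'\ge j'$ imply $C\otimes C'\ge j+j'$.
As $BS^1$ has finite type, the homotopy fixed point functor $C\mapsto C^{hS^1}$ commutes with
$\otimes A$ on complexes that are bounded below, and it preserves the property $C\ge j$.

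\subsection{The prequantum torus bundle}

Let $T$ be the torus with $\pi_1(T)=\pi_2(B)$, and let $\widehat B\to B$ be the principal $T$-bundle
with 2-connected total space. The group $T\times S^1$ acts on the free loop space $L\widehat B$ by
$((t,z)\gamma)(\theta)=t\,\gamma(z^{-1}\theta)$. We form the homotopy quotients
\[
\cL:=L\widehat B\times_T ET\,,\qquad Z:=\cL\times_{S^1}ES^1\,,\qquad Y:=LB\times_{S^1}ES^1\,.
\]
Since $\widehat B$ is 2-connected, $Z$ is simply connected and of finite type.
We identify $\widehat B\times_TET$ with $B$ up to homotopy. The constant loops and the bundle
projection then give maps
\[
B\times BS^1\to Z\to Y\,.
\]
The projection $Z\to BT\times BS^1$ yields classes $x_1,\dots,x_m,u\in H^2(Z,\Z)$.

Fix $p_0\in\widehat B$ over $b_0$. For $\sigma\in\mathrm{Hom}(S^1,T)=\Z^m$, the loop
$\theta\mapsto\sigma(\theta)p_0$ is fixed by the graph of $\sigma$. It therefore defines a map
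$j_\sigma\colon BS^1\to Z$ with
\begin{equation}\label{weights}
j_\sigma^*u=u\,,\qquad j_\sigma^*x_l=\sigma_l\,u\,.
\end{equation}
All the $j_\sigma$ cover the same map $BS^1\to Y$, given by the constant loop at $b_0$.

\begin{Remark}[\bf Differential forms]
Suppose that $B$ is a manifold and $T=S^1$, so that $\widehat B$ prequantizes a closed 2-form.
Averaging the connection form over loops makes $L\widehat B\to L\widehat B/T$ a prequantum bundle
for the averaged 2-form. Rotation acts on $L\widehat B/T$ with the action functional as its
Hamiltonian, and \eqref{weights} lists the values of this Hamiltonian at fixed points.
\end{Remark}

\subsection{Localization with bounded denominators}

By a theorem of Goodwillie \cite{Go}, the rational equivariant cohomology of the free loop space
of a simply connected space reduces to that of a point once $u$ is inverted.
We need a version for $Z$, with integer coefficients. The following lemma is a form of
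Goodwillie's vanishing theorem for graded algebras.
We write $\HH(\sA/\Lambda)=S^1\otimes_\Lambda\sA$ for the Hochschild complex of a $\Lambda$-algebra,
with its circle action, and omit $\Lambda$ if it equals $\Z$.

\begin{Lemma}\label{graded}
Let $\sS$ be an algebra with an additional grading by weights $v\ge0$, and let $V$ be a complex with
trivial action. For $v\ge1$, the cohomology of $(V\otimes\HH(\sS)_v)^{hS^1}$ is annihilated by $vu$.
\end{Lemma}

\begin{proof}
Let $|\sS|$ be the underlying algebra, placed in weight zero, and let $t$ have weight one.
The grading defines a morphism of graded algebras $\sS\to|\sS|\otimes\Z[t]$, and $t\mapsto1$ is a left
inverse on underlying algebras. So $\HH(\sS)_v$ is an equivariant retract of
$\HH(|\sS|)\otimes\HH(\Z[t])_v$. The weight $v$ part of the cyclic bar construction of $\mathbb N$
is $S^1/C_v$, whence $\HH(\Z[t])_v\simeq C_*(S^1/C_v)$.
For any complex $U$ with circle action, $(U\otimes C_*(S^1/C_v))^{hS^1}\simeq U^{hC_v}[1]$,
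and $vu=0$ in $H^2(BC_v,\Z)$.
\end{proof}

Set $\nu(w):=(w!)^{w+1}$ if $c=1$, and $\nu(w):=w!$ if $c\ge2$.

\begin{Theorem}\label{localization}
The algebra $R=C^*(Z)$ is the colimit of a filtered algebra $R_0\to R_1\to\cdots$, with
$R_0=C^*(BS^1)$, which has the following properties.
\begin{itemize}
\item[\rm(a)] $R/R_w\ge c(w+1)$.
\item[\rm(b)] If $A$ is an abelian group, and $y\in H^*(R_w\otimes A)$ maps to zero in $H^*(BS^1,A)$
under every $j_\sigma^*$, then $\nu(w)u^\ell y=0$ for some $\ell$.
\end{itemize}
\end{Theorem}

\begin{proof}
Let $\Lambda=C^*(BT)$ and $\sA=C^*(B)$. The space $\cL$ is the fiberwise free loop space of
$B\to BT$, so evaluation of loops gives an equivariant morphism
$\HH(\sA/\Lambda)\to C^*(\cL)$. Now $\cL$ is the homotopy pullback of
$B\to B\times_{BT}B\leftarrow B$, and both $BT$ and $B\times_{BT}B$ are simply connected and of
finite type. By the Eilenberg--Moore theorem, applied twice, the morphism is an equivalence.

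Let $D=2$ if $c=1$. If $c\ge2$, then $\Lambda=\Z$, and we take $D>\dim B$.
The truncations $\Lambda_w=\tau^{\le Dw}\Lambda$ and $\sA_w=\tau^{\le Dw}\sA$ are filtered algebras.
We define
\[
\sH_\bullet:=\HH(\sA_\bullet/\Lambda_\bullet)\,,\qquad R_w:=\sH_w^{hS^1}\,.
\]
Passage to the colimit and to the associated graded both commute with $\HH$.
So $\sH_\bullet$ has colimit $C^*(\cL)$, and $\gr\,\sH=\HH(\gr\,\sA/\gr\,\Lambda)$. In particular $\sH_0=\Z$.
Put $\sS:=\Z\otimes_{\gr\Lambda}\gr\,\sA$, and filter $\gr\,\Lambda$ by its ideals of weight $\ge a$.
This exhibits $\gr_w\sH$ as an iterated equivariant extension of the complexes
\begin{equation}\label{pieces}
\gr_a\Lambda\otimes\HH(\sS)_v\,,\qquad a+v=w\,.
\end{equation}
The term with $v=0$ is the one that comes from $\Lambda_\bullet\to\sH_\bullet$.

(a) We claim that $\sS_v\ge cv+1$ for $v\ge1$. If $c\ge2$, then $\sS_1$ is the reduced cochain complex
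of $B$ and $\sS_v=0$ for $v\geq 2$, so this is clear.
Let $c=1$, and put $U=\gr\,\sA/\gr\,\Lambda$. Then $U_0=U_1=0$.
The cohomology of $\gr_v\sA$ lies in degrees $2v-1$ and $2v$, so $\gr_v\sA\ge2v-2$.
Moreover $\gr_2\sA\ge3$, because $H^3(B,\Z)$ is torsion free.
As $\gr_v\Lambda[1]$ is a free group in degree $2v-1$, we find $U_v\ge v+1$ for all $v$.
In positive weights $\sS$ agrees with $\Z\otimes_{\gr\Lambda}U$. The bar construction builds this from
the complexes $\gr_{v_1}\Lambda[1]\otimes\dots\otimes\gr_{v_k}\Lambda[1]\otimes U_{v_0}$ with $v_i\ge1$.
Since $2v_i-1\ge v_i$, the claim follows.

The complex $\HH(\sS)$ is built from $\sS\otimes(\sS_{>0}[1])^{\otimes k}$, with finitely many $k$ in each
weight. Hence $\HH(\sS)_v\ge cv$, and \eqref{pieces} gives $\gr_w\sH\ge cw$.
Thus $C^*(\cL)/\sH_w\ge c(w+1)$. Taking homotopy fixed points we obtain (a), which
also shows that $R$ is the colimit of the $R_w$.

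(b) The quotient $\sH_w/\Lambda_w$ is an iterated extension of the complexes
$\gr_a\Lambda\otimes\HH(\sS)_v$ with $v\ge1$ and $a+v\le w$.
By Lemma \ref{graded}, the cohomology of $(\sH_w/\Lambda_w\otimes A)^{hS^1}$ is annihilated by $\mu u^\ell$
for some $\ell$. Here $\mu=1!\,2!\cdots w!$ if $c=1$, and $\mu=w!$ if $c\ge2$, since then only $a=0$ occurs.
So $\mu u^\ell y$ comes from a class $f$ for $(\Lambda_w\otimes A)^{hS^1}$, that is, from a homogeneous
polynomial $f(x,u)$ with coefficients in $A$, of degree at most $w$ in $x$.

By \eqref{weights}, we have $f(\sigma,1)=0$ for all $\sigma\in\Z^m$. If $c\ge2$, then $m=0$ and $f=0$.
If $c=1$, expand $f(x,1)=\sum_{|\alpha|\le w}f_\alpha\,(x)_\alpha$ in products of falling factorials.
Taking finite differences at the origin gives $\alpha!f_\alpha=0$. Hence $w!f=0$, and $w!\,\mu$ divides $\nu(w)$.
\end{proof}

\section{Nodal discs}

We now construct the fibration $\cE\to Y$ of \eqref{diagram}, and use Theorem \ref{localization}
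to find a homological substitute for a section of $\cW\to B$.

\subsection{Chains of spheres}

Let $L=(L_0,\dots,L_k)$ be complex lines in $\C^b$, and let $s=(s_1,\dots,s_k)$ be linear maps
$s_j\colon L_{j-1}\to L_j$. Write points of $L_j\cup\{\infty\}=\mathbb P(L_j\oplus\C)$ as $z_j=[v_j:t_j]$, and put
\[
C(L,s):=\{(z_0,\dots,z_k)\,;\ t_{j-1}v_j=t_j\,s_j(v_{j-1})\text{ for }1\le j\le k\}\,.
\]
If $s_j\ne0$, the $j$-th equation reads $z_j=s_j(z_{j-1})$. If $s_j=0$, it says that $z_j=0$ or
$z_{j-1}=\infty$. So $C(L,s)$ is a chain of spheres, with one node for each vanishing $s_j$,
and with smooth marked points $0=(0,\dots,0)$ and $\infty=(\infty,\dots,\infty)$.
These are the expanded degenerations of \cite{Li}.

The data $(L,s)$ form a smooth quasi-projective variety $\cV$, and the chains form a projective
family $\cC\to\cV$. Its total space is smooth. Indeed, where $z_{j-1}\ne0$ and $z_j\ne\infty$,
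coordinates are obtained from those of $\cV$ by replacing $s_j$ with $1/z_{j-1}$ and $z_j$.
Where $z_0\neq\infty$ or $z_k\ne0$, the point $z_0$, respectively $z_k$, determines all the others.

Let $\Delta(L,s)\subseteq C(L,s)$ be the part where $|z_k|\le1$. Its boundary is the unit circle
of $L_k$, and $\{\frac12\le|z_k|\le1\}$ is a collar.

\begin{Definition}
A \emph{nodal disc} in $B$ is a triple $(L,s,F)$, where $F\colon\Delta(L,s)\to B$ is continuous and
$F(0)=b_0$. The \emph{trivial disc} has $k=0$, $F=b_0$, and $L_0$ equal to the first coordinate axis $L_*$.
\end{Definition}

For fixed $k$ and $b$, we topologize the nodal discs by $(L,s)$ and the Hausdorff distance between
the graphs of $F$. We let $\cE$ be the colimit over $b$ and $k$, where $k$ is increased by appending
$L_{k+1}=L_k$ and $s_{k+1}=\mathrm{id}$. A map from a compact polyhedron $X$ to $\cE$ then consists of a map
$X\to\cV$, for some $k$ and $b$, and a continuous map $F$ on the resulting family of discs.
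Viewing $Y$ as the space of lines in $\C^\infty$ with a map from their unit circle to $B$,
we obtain the boundary map $\partial\colon\cE\to Y$.

\begin{Lemma}\label{disc}
The map $\partial$ is a Serre fibration. Let $\cE^0\to BS^1$ be its restriction to the constant loop
at $b_0$, and $\Phi^0$ the fiber over $L_*$. Then $H_*(\Phi^0,\Z)\to H_*(\cE^0,\Z)$ is injective.
\end{Lemma}

\begin{proof}
To lift a homotopy, identify the moving line with $L_k$ by a continuous family of unitary maps,
compose $s_k$ with these, and insert the homotopy of loops in the collar.

For $(L,s,F)\in\cE^0$, extend $F$ to $C(L,s)$ by the constant $b_0$. Given a line $L_{k+1}$ and a map
$s_{k+1}$ of norm at most one, we get a new element of $\cE^0$ by appending these and composing $F$ with the map that
forgets $z_{k+1}$. Indeed, $|z_{k+1}|=1$ implies $|z_k|\ge1$.
The choice $L_{k+1}=L_*$, $s_{k+1}=0$ defines a map $\cE^0_k\to\Phi^0_{k+1}$, where the subscript is the stage
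of the colimit. On $\Phi^0_k$, the choices $s_{k+1}=t\cdot\mathrm{id}$ with $0\le t\le1$ give a homotopy from this map to the
inclusion. So a class of $\Phi^0_k$ that vanishes in $\cE^0_k$ vanishes in $\Phi^0_{k+1}$.
\end{proof}

Let $\cW$ be the path component of the trivial disc in the space of nodal discs with constant boundary.
The boundary value and the line $L_k$ give a fibration $\cW\to B\times BS^1$, and hence a map $\cW\to B$.

\subsection{Homological sections}

By a local system on a space we mean a functor from its fundamental $\infty$-groupoid to complexes.
Its limit is denoted by $\Gamma$. A map $f\colon X\to X'$ defines a local system $\cH_f=f_!\Z$ on $X'$,
whose stalks are the chain complexes of the homotopy fibers. Here $f_!$ is left adjoint to $f^*$.
We write $\tau_{\le q}\cH_f$ for the quotient that retains the homology groups $H_0,\dots,H_q$.

\begin{Definition}
Let $f$ have connected homotopy fibers. A \emph{$q$-section of degree $N$} is a morphism
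$\Z\to\tau_{\le q}\cH_f$ whose composition with $\tau_{\le q}\cH_f\to\tau_{\le0}\cH_f=\Z$
is multiplication by $N$.
\end{Definition}

\begin{Proposition}\label{section}
For every $q\ge0$, the map $\cW\to B$ has a $q$-section of degree $N$, where
$N=((2q)!)^{q(q+2)}$ if $c=1$, and $N=(\lfloor q/(c-1)\rfloor!)^q$ if $c\ge2$.
\end{Proposition}

\begin{proof}
Put $\lambda(i)=2i$ if $c=1$, and $\lambda(i)=\lfloor i/(c-1)\rfloor$ if $c\ge2$. Then
$\prod_{i=1}^q\nu(\lambda(i))$ divides $N$, and
\begin{equation}\label{ineq}
c\,(\lambda(j)-\lambda(i)+1)\ge j-i+2\qquad\text{for }j>i\,.
\end{equation}
Pull $\cE$ back to $Z$, and take the component of the trivial disc over the constant loop $p_0$.
Since $Z$ is simply connected, this is a fibration with connected fiber $\Phi$ and constant
coefficient groups $A_i=H_i(\Phi,\Z)$. Over $B\times BS^1$ it restricts to $\cW$.
Let $\cH$ be its local system of chains, and let $\cH^i$ be the truncation with homology
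$A_i,\dots,A_q$. There are exact triangles of $R$-modules
\begin{equation}\label{triangle}
\Gamma(\cH^{i+1})\to\Gamma(\cH^i)\to R\otimes A_i[i]\to\Gamma(\cH^{i+1})[1]\,.
\end{equation}

We first lift \eqref{triangle} to triangles of filtered $R_\bullet$-modules
\begin{equation}\label{filtered}
\sG^{i+1}_\bullet\to\sG^i_\bullet\to R_{\bullet+\lambda(i)}\otimes A_i[i]\to\sG^{i+1}_\bullet[1]\,,
\end{equation}
by descending induction from $\sG^{q+1}=0$. The last arrow of \eqref{triangle} is determined by
a morphism of complexes $A_i[i-1]\to\Gamma(\cH^{i+1})$. We have to lift this morphism to
$\sG^{i+1}_{-\lambda(i)}$. The quotient $\Gamma(\cH^{i+1})/\sG^{i+1}_{-\lambda(i)}$ is an iterated extension of
the complexes
\[
(R/R_{\lambda(j)-\lambda(i)})\otimes A_j[j]\,,\qquad i<j\le q\,.
\]
By Theorem \ref{localization}(a) and \eqref{ineq}, its cohomology lies in degrees $\ge2-i$.
Since $A_i[i-1]$ lies in degree $1-i$, every morphism from it to this quotient is zero.
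So the lift exists, and it defines $\sG^i_\bullet$.

Now put $\sK_i:=\sG^0_0/\sG^{i+1}_0$. Then $\sK_0=R_0$, and we have morphisms of exact triangles of $R_0$-modules
\[
\xymatrix{
R_{\lambda(i)}\otimes A_i[i]\ar[r]\ar[d]&\sK_i\ar[r]\ar[d]&\sK_{i-1}\ar[d]\\
R\otimes A_i[i]\ar[r]&\Gamma(\tau_{\le i}\cH)\ar[r]&\Gamma(\tau_{\le i-1}\cH)\,.
}
\]
We claim that the connecting homomorphism of the corresponding triangle for $j_\sigma^*\cH$ is zero.
The fibration pulls back under $j_\sigma$ to a component $\cE_\sigma$ of $\cE^0$.
Let $A'=H_i(\cE_\sigma,\Z)$, and choose a class in $H^i(\cE_\sigma,A')$ that induces the identity on $A'$.
By adjunction, this is a morphism $\tau_{\le i}j_\sigma^*\cH\to A'[i]$. On $A_i[i]$ it is given by the map
$A_i\to A'$, which is injective by Lemma \ref{disc}. As $BS^1$ has free homology,
$H^*(BS^1,A_i)\to H^*(BS^1,A')$ is injective as well. So $A_i[i]\to\tau_{\le i}j_\sigma^*\cH$ is
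injective in cohomology over $BS^1$, as claimed.

The obstruction to lifting a class from $\sK_{i-1}$ to $\sK_i$ lies in
$H^*(R_{\lambda(i)}\otimes A_i)$, and by the claim it vanishes under every $j_\sigma^*$.
By Theorem \ref{localization}(b), the class lifts after multiplication by $\nu(\lambda(i))$ and a power of $u$.
Starting from $1\in H^0(\sK_0)$, we conclude that $Nu^\ell$ lifts to $\sK_q$ for some $\ell$.
Restricting to $B\times BS^1$, we obtain a morphism $\Z[-2\ell]\to\tau_{\le q}\cH$ that lifts $Nu^\ell$.

Finally, let $\mathrm{pr}\colon B\times BS^1\to B$ be the projection. Then $\mathrm{pr}_!\cH$ is the local
system of $\cW\to B$, and $\tau_{\le q}\mathrm{pr}_!\tau_{\le q}\cH=\tau_{\le q}\mathrm{pr}_!\cH$.
The composition
\[
\Z\to C_*(BS^1)[-2\ell]\to\mathrm{pr}_!\tau_{\le q}\cH\to\tau_{\le q}\mathrm{pr}_!\cH\,,
\]
whose first arrow is the homology class dual to $u^\ell$, is a $q$-section of degree $N$.
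\end{proof}

\section{Holomorphic sections}

We show that a Hamiltonian fibration splits integrally over every compact family in $\cW$.
Counting sections goes back to Seidel \cite{Se} and \cite{LMP}, and a nodal family is used in \cite{AMS}
to compare a given bundle with the trivial one. We arrange the argument so that the only
analytic input is the virtual class of a closed symplectic manifold.

\subsection{The integral virtual class}

We write $H^{BM}_*$ for Borel--Moore homology. The following is a consequence of the
global Kuranishi charts of Abouzaid, McLean and Smith and the integral Euler cycle of Bai and Xu.

\begin{Theorem}{\rm\cite{AMS,BX}, \cite[\S2]{BPX}}\label{vfc}
Let $\widehat Q$ be a closed symplectic manifold with a tame almost complex structure.
Let $\overline\cM$ be the space of stable genus zero maps with two marked points in a given homology class,
and let $d$ be its virtual dimension. There is a class in $H^{BM}_d(\overline\cM,\Z)$ that restricts to a
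fundamental class on every open subset that consists of regular embedded spheres.
\end{Theorem}

Let us indicate how this form is read off from the references.
By \cite{AMS} (see also \cite{HS}), $\overline\cM$ is the zero set of a section of an orbibundle over an
orbifold $\mathcal U$, both oriented and normally complex. By \cite{BX}, as recalled in \cite[\S2.1]{BPX}, the section has
arbitrarily small perturbations that are transverse on the locus without isotropy.
Their zero sets in this locus are integral pseudocycles, and any two are cobordant.
Shrinking $\mathcal U$ to $\overline\cM$ gives a class in \v Cech homology, which lifts to Borel--Moore homology
by Milnor's exact sequence \cite{Mi}. Near a regular embedded sphere there is no isotropy and the original
section is topologically transverse, so there the class is the fundamental class of its zero set.

Our total spaces will be noncompact. The next lemma brings them within the scope of Theorem \ref{vfc}.

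\begin{Lemma}\label{embed}
Let $(Q,\Omega)$ be a connected, noncompact symplectic manifold, $J$ a tame almost complex structure, and
$Q'\subset Q$ a relatively compact open set. Then there is a ball $\mathbb D$ in a complex vector space such that
$(Q'\times\mathbb D,J\oplus i)$ is an open subset of a closed symplectic manifold with a tame almost complex structure.
\end{Lemma}

\begin{proof}
Taming is an open condition. After shrinking $Q$, perturbing $\Omega$ and rescaling, we may therefore
assume that $Q$ has the homotopy type of a finite complex and that $[\Omega]$ is integral.
Choose $g\colon Q\to\CP^{a}$ that pulls back the hyperplane class to $[\Omega]$, and let
$\eta\in\widetilde K^0(Q)$ be the reduced class of $TQ-g^*T\CP^a$. As $\widetilde K^0(Q)$ is nilpotent,
the equation $\xi^*-2\xi\xi^*=\eta$ can be solved for $\xi\in\widetilde K^0(Q)$ by iteration.
For $K\gg r\gg0$, extend $g$ to a map
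\[
h\colon Q\to\widehat Q:=\CP^a\times\Gr_r(\C^{K+1})\times\Gr_r(\C^K)
\]
that pulls back the two tautological bundles $S$ to $r+\xi$ and $r-\xi$.
Give each factor the K\"ahler form of the ample generator. The contributions of the two Grassmannians cancel,
so $h$ pulls back the symplectic class to $[\Omega]$.
Since $T\Gr_r(\C^K)=S^*(K-S)$ in K-theory, the Grassmannians contribute $\xi^*-2\xi\xi^*$ to the reduced class
of $h^*T\widehat Q$. Thus $h^*T\widehat Q$ is the sum of $TQ$ and a trivial complex bundle of large rank.

In large codimension, Gromov's $h$-principle \cite[Thm.\ 12.1.1]{EM} states that a map which preserves the
symplectic class, and is covered by a symplectic bundle monomorphism, is homotopic to a symplectic embedding
whose differential is homotopic to that monomorphism through symplectic ones.
We obtain a symplectic embedding of $Q$ with trivial normal bundle.
By the symplectic neighborhood theorem, a neighborhood of the closure of $Q'\times\mathbb D$ embeds as an open
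subset of $\widehat Q$, if $\mathbb D$ is small. The tame structure $J\oplus i$ extends from this closure to
$\widehat Q$, because the tame complex structures on a symplectic vector space form a contractible space.
\end{proof}

\subsection{Transport of cohomology classes}

As $\Ham(M,\omega)$ is connected, the cohomology of each fiber of a Hamiltonian fibration is
identified with that of $M$. We say that $a\in H^q(M,A)$ \emph{extends} to a bundle if it is the
restriction of a class on the total space.

\begin{Proposition}\label{transport}
Let $P\to B$ be a Hamiltonian fibration with fiber $M$. Let $X$ be a finite connected polyhedron, and
$X\to\cW$ a map that sends some $x_0\in X$ to the trivial disc. Then every $a\in H^q(M,A)$ extends to
the pullback of $P$ along $X\to\cW\to B$.
\end{Proposition}

\begin{proof}
We are given a map $X\to\cV$, and a map $F$ to $B$ on the resulting family of discs.
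We extend $F$ over each chain by its constant boundary value.
Embed $X$ in a complex vector space $V$, regard it as a subset of $V\times\cV$ by means of the graph,
and pull $\cC$ back to $V\times\cV$. Since $B$ is an absolute neighborhood retract and $\cC$ is proper, $F$
extends to the restriction $\cC_W$ of $\cC$ to a connected open neighborhood $W$ of $X$.

Let $U$ be a contractible open neighborhood of $b_0$. After shrinking $W$, the map $F$ sends the section
$0\colon W\to\cC_W$ into $U$. There is also a ball $O\subset W$ around $x_0$ such that
$\cC_O\simeq O\times\CP^1$ and $F(\cC_O)\subseteq U$.
Let $\pi\colon Q\to\cC_W$ be the bundle $F^*P$. By \cite{MW}, we may take it to be a smooth Hamiltonian fibration,
with a smooth trivialization over $F^{-1}(U)$. Write $\rho\colon Q\to W$ for the projection,
which is proper, and put $Q_O=\rho^{-1}(O)=O\times\CP^1\times M$.

Choose a Hamiltonian connection and a fiberwise compatible almost complex structure.
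Shrinking $O$, we take both to be of product form on $Q_O$. The coupling form $\tau$ of the connection
\cite[Ch.\ 6]{MS} is closed, and equals $\omega$ on $Q_O$.
Lifting the complex structure of $\cC_W$ horizontally, we get an almost complex structure $J$ on $Q$
for which $\pi$ and $\rho$ are holomorphic. Let $\kappa$ be a K\"ahler form on $\cC_W$.
After shrinking $W$, the form $\tau+K\pi^*\kappa$ tames $J$ for large $K$.
We shrink $W$ once more, and multiply $W$, $O$ and $Q$ by a ball. By Lemma \ref{embed}, we may then assume that
$(Q,J)$ is an open subset of a closed symplectic manifold $\widehat Q$ with a tame almost complex structure.

Let $\beta\in H_2(Q,\Z)$ be the class of the factor $\CP^1$ of $Q_O$, and let $\overline\cM$ be the moduli space
for its image in $H_2(\widehat Q,\Z)$. Since $c_1(\beta)=2$, the virtual dimension is $d=\dim Q+2$.
Let $\cM\subseteq\overline\cM$ be the open set of stable maps that lie in $Q$ and represent $\beta$ there.
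The class of Theorem \ref{vfc} restricts to $[\cM]\in H^{BM}_d(\cM,\Z)$.
As $W$ is K\"ahler and $\rho_*\beta=0$, every element of $\cM$ lies in a fiber of $\rho$.
The elements lying over a compact subset of $W$ form a closed subset of $\overline\cM$.
So the evaluation maps $\ev_1,\ev_2\colon\cM\to Q$ are proper.

The part of $Q$ over the section $0$ is a closed submanifold $W\times M$ of codimension two.
Let $\alpha\in H^{q+2}(Q,A)$ be the Gysin image of $1\times a$. We define $\tilde a\in H^q(Q,A)$ to be the
Poincar\'e dual of
\[
(\ev_2)_*\big(\ev_1^*\alpha\frown[\cM]\big)\in H^{BM}_{\dim Q-q}(Q,A)\,.
\]

The restriction of $\tilde a$ to $Q_O$ is computed from $\cM_O=\ev_2^{-1}(Q_O)$.
An element of $\cM_O$ has $\tau$-area zero, so its projection to $M$ is constant.
Comparing $\kappa$-areas, we see that its projection to $\CP^1$ has degree one. Hence
$\cM_O=Q_O\times\CP^1$, where $\ev_2$ is the projection to $Q_O$ and the last factor records the first marked point.
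This is a connected manifold of dimension $d$. Where the two marked points are distinct, it consists of embedded
spheres with holomorphically trivial normal bundle, and these are regular. So $[\cM]$ restricts to a
fundamental class of $\cM_O$. The class $\ev_1^*\alpha$ restricts to the product of $a$ with the point class of
the last factor. It follows that $\tilde a=\pm a$ on $Q_O$.

The pullback of $P$ to $X$ is the restriction of $Q$ to the section $\infty$ over $X$, and $\pm\tilde a$ restricts
to the required extension.
\end{proof}

\section{Hamiltonian fibrations}

We combine Propositions \ref{section} and \ref{transport}. From here on, $H_2(B,\Z)$ is allowed to
have torsion.

\subsection{The uniform bound}

\begin{Lemma}\label{transfer}
Let $P\to B$ be a Hamiltonian fibration over a finite simply connected complex.
Let $f\colon B'\to B$ be a map from a pointed, path connected space, with a $q$-section of degree $N$.
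If $a\in H^q(M,A)$ extends to the pullback of $P$ to every pointed, finite, connected polyhedron $X\to B'$,
then $Na$ extends to $P$.
\end{Lemma}

\begin{proof}
Up to weak equivalence, $B'$ is a filtered colimit of such polyhedra, so $\tau_{\le q}\cH_f$ is the
filtered colimit of the $\tau_{\le q}\cH_{f|X}$. Since $B$ is finite, $\Gamma$ commutes with filtered colimits.
Hence some $f|_X$ has a $q$-section of degree $N$.
Let $E$ be the local system on $B$ of cochains on the fibers of $P$, with coefficients in $A$.
An extension of $a$ over $X$ is a morphism $\Z\to (f|_X)^*E[q]$, or equivalently a morphism $\cH_{f|X}\to E[q]$.
As $E[q]$ has no cohomology below degree $-q$, this factors through $\tau_{\le q}\cH_{f|X}$.
Composition with the $q$-section gives a morphism $\Z\to E[q]$. This is a class in $H^q(P,A)$ that restricts to $Na$.
\end{proof}

We arrive at the main result.

\begin{Theorem}\label{main}
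Let $P\to B$ be a Hamiltonian fibration with closed, connected fiber $M$ over a finite simply connected complex.
Let $e$ be the exponent of the torsion subgroup of $H_2(B,\Z)$, let $A$ be an abelian group, and let $a\in H^q(M,A)$.
Then
\[
e^q\,\big((2q)!\big)^{q(q+2)}\,a
\]
extends to $P$. If $B$ is $c$-connected with $c\ge2$, then $(\lfloor q/(c-1)\rfloor!)^q\,a$ extends to $P$.
\end{Theorem}

\begin{proof}
We may assume that $B$ is a polyhedron. If $\pi_2(B)=H_2(B,\Z)$ is torsion free, both statements follow from
Propositions \ref{section} and \ref{transport}, by Lemma \ref{transfer} applied to $\cW\to B$.

In general, choose a projection of $\pi_2(B)$ onto its torsion subgroup $\Theta$, and let $B'$ be the homotopy fiber
of the corresponding map $B\to K(\Theta,2)$. Then $B'$ is simply connected, $\pi_2(B')$ is free, and
$f\colon B'\to B$ has homotopy fiber $K(\Theta,1)$. The obstruction to lifting an $(i-1)$-section of $f$ to an
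$i$-section lies in $H^{i+1}(B,H_i(\Theta,\Z))$, and this group is annihilated by $e$ for $i\geq1$.
So $f$ has a $q$-section of degree $e^q$.

Let $X\to B'$ be a map from a finite connected polyhedron. Attaching finitely many cells of dimensions two and three,
we factor it through a finite simply connected complex $B''$ for which $\pi_2(B'')\to\pi_2(B')$ is injective.
By the torsion free case, $((2q)!)^{q(q+2)}a$ extends over $B''$, and hence over $X$.
A second application of Lemma \ref{transfer} completes the proof.
\end{proof}

\begin{Corollary}[{\bf Localized version}]\label{localized}
Let $\dim M=2n$, and let $\Bbbk$ be a commutative ring in which $e\cdot(4n)!$ is invertible. Then
\[
H^*(P,\Bbbk)\simeq H^*(B\times M,\Bbbk)
\]
as modules over $H^*(B,\Bbbk)$, and the Serre spectral sequence degenerates at $E_2$.
If $B$ is $c$-connected with $c\ge2$, it suffices that $\lfloor2n/(c-1)\rfloor!$ be invertible.
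\end{Corollary}

\begin{proof}
Let $\Bbbk_0$ be obtained from $\Z$ by inverting the integer in question, and put $A_q=H_q(M,\Bbbk_0)$.
For $q\le2n$, choose $a_q\in H^q(M,A_q)$ inducing the identity on $A_q$.
By Theorem \ref{main}, these classes extend to $P$. The extensions define a morphism from the local system of
$\Bbbk_0$-chains on the fibers to the constant system $\bigoplus_qA_q[q]$, which is an equivalence on stalks.
Both assertions follow.
\end{proof}

\begin{Corollary}[{\bf Projective version}]
Let $P\to B$ be a smooth projective morphism with connected fibers of complex dimension $n$, over a smooth,
simply connected complex variety. Then the conclusions of Theorem \ref{main} and Corollary \ref{localized} hold.
In particular, the Leray spectral sequence degenerates over $\mathbb F_p$ for every prime $p>4n$ such that
$H_2(B,\Z)$ has no $p$-torsion.
\end{Corollary}

\begin{proof}
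A relatively ample line bundle gives a closed 2-form on $P$ that is K\"ahler on the fibers.
As $B$ is simply connected, this makes $P$ a Hamiltonian fibration \cite[\S2.1]{LM}.
Moreover, $B$ has the homotopy type of a finite complex.
\end{proof}

\subsection{Examples}

Homogeneous fibers show which features of Theorem \ref{main} are necessary.
In both examples, the base is a finite skeleton of high dimension in a classifying space.

\subsubsection{Projective spaces}

Consider the universal bundle with fiber $\CP^{k-1}$ over $B\mathrm{PU}(k)$, for which $e=k$.
The hyperplane class transgresses to a generator of $H^3(B\mathrm{PU}(k),\Z)=\Z/k$, so only its multiples by
$k\Z$ extend. Thus already for $q=2$, no bound in terms of $q$ alone can hold for all simply connected bases.

\subsubsection{Flag manifolds}

Let $G$ be a compact simply connected Lie group with maximal torus $T_G$.
Then $BT_G\to BG$ is a Hamiltonian fibration with fiber $G/T_G$ over a 3-connected base.
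For such a base, Theorem \ref{main} says that all classes of degree $q\le2p-1$ extend modulo $p$, whatever the fiber.
For $(G,p)=(G_2,2)$, $(F_4,3)$ and $(E_8,5)$, there is a class of degree $2p+2$ in $H^*(G/T_G,\mathbb F_p)$
that does not come from $BT_G$ \cite{Ka}. For these primes, the best possible range is therefore
at most $q\le2p+1$.

\section{The Hamiltonian group}

We close by restating the result in terms of the structure group, so that no condition on the fundamental group of the base remains.
Let $G$ be a path connected topological group with a continuous homomorphism to $\Ham(M,\omega)$.
Examples are $\Ham(M,\omega)$, its universal cover $\widetilde\Ham(M,\omega)$, and, if $M$ is prequantizable,
the identity component of the quantomorphism group.

A map from a finite connected complex to $BG$ factors through a finite simply connected complex whose $\pi_2$
injects into $\pi_2(BG)=\pi_1(G)$. Theorem \ref{main} applies to that complex.
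Recall that $M$ is \emph{equivariantly formal} over a field $\Bbbk$ if
$H^*(EG\times_GM,\Bbbk)\to H^*(M,\Bbbk)$ is onto. This is equivalent to injectivity in homology, which can be tested over
finite complexes. We thus obtain an analogue of Grothendieck's torsion index for these infinite dimensional groups.

\begin{Proposition}
Let $(M,\omega)$ be a closed, connected symplectic manifold of dimension $2n$.
\begin{itemize}
\item[\rm(a)] For every bundle with fiber $M$ and structure group $\widetilde\Ham(M,\omega)$ over a finite connected complex,
the cokernel of $H^*(P,\Z)\to H^*(M,\Z)$ is annihilated by $((2n)!)^{2n}$.
In particular, $M$ is equivariantly formal for $\widetilde\Ham(M,\omega)$ in every characteristic $p>2n$.
\item[\rm(b)] If $p>4n$ and $\pi_1(G)$ has no $p$-torsion, then $M$ is equivariantly formal for $G$ in characteristic $p$.
\end{itemize}
\end{Proposition}

\end{document}
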